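\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\def\cala{{\cal A}}
\def\calh{{\cal H}}
\def\calk{{\cal K}}
\def\calm{{\cal M}}
\def\calo{{\cal O}}
\def\C{{\mathbb C}}
\def\col{{\mathbf c}}
\def\row{{\mathbf r}}
\def\db{\bar\partial}
\def\dom{\mathop{\rm dom}}
\def\re{\mathop{\rm Re}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Ric{{\rm Ric}}
\def\proof{\noindent\underline{Proof}. }

\newtheorem{theorem}{THEOREM}
\newtheorem{proposition}{PROPOSITION}
\newtheorem{corollary}{COROLLARY}

\begin{document}

\begin{center}
{\large\bf STABLE BUNDLES AND REPRESENTATIONS\\ OF THE YANG-MILLS ALGEBRA}\\[4mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Commuting operators $Z_1,\dots,Z_n$ with $\sum_i[Z_i^\dagger,Z_i]=m$ define a $\ast$-representation of the Yang-Mills algebra in dimension $2n$. Extending a conjecture of Nekrasov, Bhattacharya and Kontsevich proposed that an $m$-dimensional coherent sheaf on $\C^n$ with a Hermitian Yang-Mills metric at infinity determines such operators. We prove existence, uniqueness and regularity for every $m\geq2$, for torsion-free sheaves on varieties, provided that both are smooth at infinity. The equation at infinity is twisted by a square root of the canonical bundle. For cones we also prove the converse: a vector bundle $E$ on a projective manifold is slope polystable if and only if $\oplus_kH^0(E(k))$ carries a graded solution of Gaussian growth. In particular every stable bundle on every submanifold of $\mathbb P^{n-1}$ yields a simple unitary module over the Yang-Mills algebra, from which it can be recovered up to twist.
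\end{abstract}

\section{Introduction}

The purpose of this paper is to construct unitary representations of the Yang-Mills algebra from algebraic varieties and stable vector bundles.\\

The Euclidean Yang-Mills algebra $\cala$ in dimension $2n$ has generators $\nabla_0,\dots,\nabla_{2n-1}$, relations $\sum_\lambda[\nabla_\lambda,[\nabla_\lambda,\nabla_\mu]]=0$, and involution $\nabla_\lambda^\ast=-\nabla_\lambda$. Connes and Dubois-Violette \cite{CDV} determined its homological properties. Its $\ast$-representations are the operator solutions of the Yang-Mills equations, and the problem of understanding them was raised by Nekrasov \cite{Nek}. Herscovich and Solotar \cite{HS} showed that the Weyl algebras are quotients of $\cala$ for $n\geq2$.\\

Let $Z_1,\dots,Z_n$ be commuting operators on a pre-Hilbert space, with adjoints $Z_i^\dagger$ acting on the same space, and suppose that
\begin{equation}
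\sum_{i=1}^n[Z_i^\dagger,Z_i]=m .
\label{nek}
\end{equation}
Put $\nabla_{2i-2}=Z_i-Z_i^\dagger$ and $\nabla_{2i-1}=\sqrt{-1}\,(Z_i+Z_i^\dagger)$. The Jacobi identity gives $\sum_\lambda[\nabla_\lambda,[\nabla_\lambda,Z_j]]=2[\sum_i[Z_i^\dagger,Z_i],Z_j]=0$. Together with the adjoint relations, this shows that we have a $\ast$-representation of $\cala$. If the $Z_i$ are the multiplications by $z_i$ on a given module $M$ over $S=\C[z_1,\dots,z_n]$, then (\ref{nek}) is a nonlinear equation for the inner product of $M$. It is an infinite-dimensional version of King's equation \cite{King}.\\

For $n=m=2$, solutions come from the noncommutative ADHM construction \cite{NS}, \cite{Fur}, and there are explicit $U(n)$-invariant solutions for $m=n$ \cite{Nek}. Curves, where $m=1$, were considered in \cite{CT} and \cite{AHK} as quantum minimal surfaces. Bhattacharya and Kontsevich \cite{BK} record two conjectures of Nekrasov for $m=n$: a solution with prescribed behaviour at infinity exists and is unique, and its classical limit is a Hermitian Yang-Mills metric. They propose to extend this to sheaves of any pure dimension $m$, the boundary datum being a Hermitian Yang-Mills metric on the sheaf induced at infinity.\\

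We prove this extension for all $m\geq2$, when $M$ is torsion-free over an irreducible variety $X$ and both are smooth at infinity. Arbitrary isolated singularities are allowed. The flat case $X=\C^n$ is included, but two features appear only beyond it. The curvature of $X$ enters the classical equation, which becomes the Hermitian Yang-Mills equation for $M\otimes K_X^{-1/2}$. And bundles on all projective manifolds occur at infinity, which leads to a Kobayashi-Hitchin correspondence for the single algebraic equation (\ref{nek}). We do not treat curves, nonreduced supports, or singularities which reach infinity, and the necessity of stability is proved only for cones.\\

In Section 2 we rewrite (\ref{nek}) as the fixed point equation of an order preserving map, built like the geometric mean of Pusz-Woronowicz and Ando \cite{PW}, \cite{An}. In Section 3 we construct a subsolution and a supersolution by refining H\"ormander's estimate \cite{Ho}, \cite{De}. Existence and uniqueness (Theorem 1), regularity (Theorem 2) and the classical limit are established in Section 4. The correspondence with stable bundles (Theorem 3) is the subject of Section 5.\\

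The commutative models for these results are the theorem of Donaldson and Uhlenbeck-Yau \cite{Do}, \cite{UY}, which we use, and its noncompact version due to Bando \cite{Ba}. The twist by $K^{-1/2}$ already occurs in Wang's work on limits of balanced metrics \cite{Wa}. Balanced metrics live on one space $H^0(E(k))$ at a time, whereas (\ref{nek}) couples all the degrees. An appendix states the analytic results that we quote.

\section{The equation as a fixed point problem}

Fix $m>0$. Let $M$ be an $S$-module and let $h$ be an inner product on $M$, with completion $\calh$. We write $h(f)$ for $h(f,f)$, and likewise for other Hermitian forms. Set $z_0=1$ and define
\[
\col f=(z_0f,\dots,z_nf),\qquad \row(g_0,\dots,g_n)=\sum_{i=0}^nz_ig_i\qquad(f,g_i\in M).
\]
Then $\|\row^\ast f\|^2=\sup_g\,\big(2\re h(f,\row g)-\sum_ih(g_i)\big)$, the supremum being infinite when $f\notin\dom\row^\ast$. The {\sl defect} of $h$ is
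\[
\delta_h(f)=\|\col f\|^2-\|\row^\ast f\|^2-m\|f\|^2=\sum_{i=1}^n\big(\|Z_if\|^2-\|Z_i^\dagger f\|^2\big)-m\|f\|^2 .
\]
We call $h$ a {\sl subsolution} if $\delta_h\geq0$ on $M$. We call it a {\sl supersolution} if $\col$ is closable, $\dom\bar\col=\dom\row^\ast$, and $\delta_h\leq0$ on this domain. If in addition $\delta_h=0$, then $h$ is a {\sl solution}. For a solution, $\sum Z_i^\dagger Z_i=\sum Z_iZ_i^\dagger+m$ is thus an equality of self-adjoint operators.\\

Let $\calk(h)$ be the set of positive semidefinite Hermitian forms $k$ on $M$ such that
\begin{equation}
2\re k(f,\row g)+m\,k(f)\leq\sum_{i=0}^n\big(h(z_if)+h(g_i)\big)\qquad\mbox{for all }f,g_i\in M.
\label{lmi}
\end{equation}
This set increases with $h$, and $h$ is a subsolution exactly when $h\in\calk(h)$. Put
\[
\Phi_h(f)=\sum_{i=0}^nh(z_if),\qquad \Pi_h(u)=\inf\Big\{\sum_{i=0}^nh(g_i):\row g=u\Big\},
\]
so that $\Pi_h\leq h\leq\Phi_h$. On the completion of $M$ for $\Phi_h$, the form $\Pi_h$ is represented by an operator $p$ with $0\leq p\leq1$.

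\begin{proposition}
The set $\calk(h)$ has a largest element $T(h)$. If $T(h)=h$ and $p$ is injective, then $h$ is a solution.
\end{proposition}

\proof We work in the completion for $\Phi_h$. Taking $g=0$ in (\ref{lmi}) shows that each $k\in\calk(h)$ is represented by a bounded operator $q\geq0$. Condition (\ref{lmi}) then reads
\[
2\re\langle qf,u\rangle+m\langle qf,f\rangle\leq\langle f,f\rangle+\langle pu,u\rangle\qquad\mbox{for all }f,u.
\]
Let $\tau(x)=(x+m^2x^2/4)^{1/2}-mx/2$, so that $\tau^2=x(1-m\tau)$. By this identity $q=\tau(p)$ satisfies the condition. Conversely let $q$ satisfy it, and put $p_\epsilon=p+\epsilon$. The choice $u=p_\epsilon^{-1}qf$ gives $qp_\epsilon^{-1}q+mq\leq1$. For $y=p_\epsilon^{-1/2}qp_\epsilon^{-1/2}$ this means $(y+m/2)^2\leq p_\epsilon^{-1}+m^2/4$. The square root is operator monotone, so $q\leq\tau(p_\epsilon)$, and $q\leq\tau(p)$ in the limit.

For the second assertion, identify the completion with a space $L^2(d\varsigma)$ on which $p$ is multiplication by a function with values in $(0,1]$, and write $\tau=\tau(p)$. If $h=T(h)$, then $\calh=L^2(\tau\,d\varsigma)$, and $\col$ is closable with $\dom\bar\col=L^2(d\varsigma)$. For $f\in\calh$, the number $\|\row^\ast f\|$ is the norm of $h(\cdot,f)$ with respect to $\Pi_h$. Hence
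\[
\|\row^\ast f\|^2=\int\tau^2p^{-1}|f|^2d\varsigma=\int(1-m\tau)|f|^2d\varsigma .
\]
Since $1-m\tau\geq\tau(1)^2>0$, the two domains agree and $\delta_h=0$. $\square$

\begin{proposition}
Let $h$ be a supersolution.\\
(i) Every $k\in\calk(h)$ satisfies $k\leq h$.\\
(ii) Suppose that no nonzero finite-dimensional subspace of $\dom\bar\col$ is stable under the $z_i$. If $k$ is a subsolution and $k-h$ is represented by a compact operator on $\calh$, then $k\leq h$.
\end{proposition}

\proof Let $Q=\bar\row\,\row^\ast$. This is a positive self-adjoint operator with form domain $\dom\bar\col$, and its form norm is equivalent to $\|\bar\col f\|$. Put $f_t=e^{-t(Q+m/2)}f$.

(i) By (\ref{lmi}) with $g=(u,0,\dots,0)$, the form $k$ extends continuously to $\dom\bar\col\times\calh$. So (\ref{lmi}) remains true for $f\in\dom\bar\col$ and $g\in\dom\bar\row$. Take $f\in\dom Q$ and $g=\row^\ast f$. Since $\delta_h\leq0$, the right side is at most $2h(f,Qf)+mh(f)$. The form $k'=h-k$ therefore satisfies $2\re k'(f,Qf)+mk'(f)\geq0$. For $f\in M$ it follows that $k'(f_t)$ is nonincreasing in $t$. It tends to $k'(f)$ as $t\to0$ and to $0$ as $t\to\infty$. Hence $k'(f)\geq0$.

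(ii) Suppose that $\lambda=\sup k/h>1$. By compactness, the form $k'=\lambda h-k\geq0$ has a nonzero finite-dimensional kernel $V$ in $\calh$. The same substitution in the inequality $k\in\calk(k)$ gives
\begin{equation}
2\re k'(f,Qf)+mk'(f)\geq\sum_{i=0}^n\big(k'(z_if)+k'((\row^\ast f)_i)\big)\geq0
\label{strong}
\end{equation}
for $f\in\dom Q$. Thus $k'(f_t)$ is nonincreasing, and $f\mapsto f_t$ maps $V$ into $V$. This map is injective, hence onto $V$, so that $V\subset\dom Q$. Now (\ref{strong}) gives $z_iV\subset V$, a contradiction. $\square$

\section{Gaussian inner products}

From now on $X\subset\C^n$ is an irreducible algebraic variety of dimension $m\geq2$, and $M\neq0$ is a finitely generated torsion-free $\calo(X)$-module, with analytic sheaf $\calm$. We assume that both are {\sl smooth at infinity}, in the following sense.
\begin{itemize}
\item The closure $\bar X\subset\mathbb P^n$ is smooth along the hyperplane at infinity and meets it transversally, in a manifold $Y\subset\mathbb P^{n-1}$.
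\item A coherent extension of $M$ to $\bar X$ is given which is locally free near $Y$. Its restriction to $Y$ is denoted by $E$.
\end{itemize}
Then $Y$ is connected, and the set $\Sigma$ where $X$ is singular or $M$ is not locally free is finite. Put $X^\circ=X\setminus\Sigma$ and $\rho=(1+|z|^2)^{1/2}$.\\

We use the K\"ahler forms $\omega=i\partial\db|z|^2$ on $X^\circ$ and $\omega_Y=i\partial\db\log|z|^2$ on $Y$, and we denote by $\Lambda$ and $\Lambda_Y$ the corresponding traces. The curvature $\Theta$ is normalized by $\Theta(e^{-\varphi})=i\partial\db\varphi$, and its positivity is meant in the sense of Nakano. Greek indices refer to unitary frames of $T^{1,0}X^\circ$. The second fundamental form of $X^\circ$ is $b_{i,\alpha\beta}=\nabla_\alpha\nabla_\beta z_i$. By the Gauss equation
\[
\kappa=\sum|b_{i,\alpha\beta}|^2=-\Lambda\Ric .
\]

Our boundary datum will be a Hermitian metric $H_\infty$ on $E$ such that
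\begin{equation}
\Lambda_Y\big(\Theta(H_\infty)+\tfrac12\Ric_Y\big)=\mu .
\label{he}
\end{equation}
The constant $\mu$ is determined by $E$ and $Y$, by integration of the trace. A conformal change reduces (\ref{he}) to the Hermitian Yang-Mills equation. So (\ref{he}) is solvable if and only if $E$ is slope polystable for $\calo_Y(1)$. Set
\[
\nu=\frac{\mu}{m-1}-\frac m2 .
\]

Given any metric $H_\infty$ on $E$, extend it to a smooth metric $\bar H$ near $Y$ in $\bar X$. Choose a smooth metric $H$ on $\calm|_{X^\circ}$ which equals $|z|^{2\nu}\bar H$ outside a bounded set, and which is induced near $\Sigma$ by an embedding of $M$ in a free $\calo(X)$-module. The associated {\sl Gaussian inner product} is
\[
h_H(f)=\int_{X^\circ}|f|_H^2\,e^{-|z|^2}\omega^m .
\]
By the maximum principle this norm controls holomorphic sections uniformly on compact sets. By Montel's theorem, other choices of $H$ with the same $H_\infty$ give equivalent inner products which differ from $h_H$ by compact forms.\\

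For $\lambda\geq0$ small, the part of $\lambda X$ in the shell $1/2\leq|z|\leq2$, with its bundle and the metric $\bar H$, depends smoothly on $\lambda$. Indeed these are parallel slices of the affine cone over $\bar X$. For $\lambda=0$ one finds the cone over $Y$, on which $\Ric=\Ric_Y-m\omega_Y$. It follows that, at infinity,
\begin{equation}
\nabla^jb=O(\rho^{-1-j}),\qquad\Theta(H)=O(\rho^{-2}),
\label{decay}
\end{equation}
\begin{equation}
\Lambda\Theta(H)-\tfrac12\kappa=|z|^{-2}\Big(\Lambda_Y\big(\Theta(H_\infty)+\tfrac12\Ric_Y\big)-\mu\Big)+O(\rho^{-3}).
\label{mean}
\end{equation}

To solve $\db$-equations across $\Sigma$ we use a resolution. By \cite{Hi} and \cite{RG} there is an ideal $\mathfrak a\subset\calo(X)$, with zeros in $\Sigma$, whose blow-up $\pi:\tilde X\to X$ is smooth and for which $\tilde\calm=\pi^\ast\calm/\mbox{torsion}$ is locally free. Write $\mathfrak a\calo_{\tilde X}=\calo(-D)$. This line bundle has a metric which is trivial outside a compact set and positively curved near $D$. Adding a small multiple of its curvature to $\pi^\ast\omega$ gives a complete K\"ahler form $\tilde\omega$, equal to $\omega$ outside a compact set. We fix $N$ so large that the following two conditions hold.
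\begin{itemize}
\item The sheaf $\pi_\ast\tilde\calm(-ND)$ is that of the module $M'=\mathfrak a^NM$, which has finite codimension in $M$.
\item The bundle $W=\tilde\calm(-ND)\otimes K_{\tilde X}^{-1}$ has a smooth metric which is positively curved near $D$, and which is induced by $H$ and $\omega$ outside a compact set.
\end{itemize}
Over $X^\circ$ we use $\omega$ to identify metrics on $W$ with metrics on $\calm$. The metric just chosen becomes a metric $G\geq cH$, with $c>0$, and its curvature on $W$ is $\Theta(G)+\Ric$. If $\Sigma$ is empty we take $\tilde X=X$, $M'=M$ and $G=H$.\\

For $R\geq1$ put
\[
\varphi_R=-2R\arctan(R/\rho),\qquad w_R=\frac{R^2}{\rho(R^2+\rho^2)} .
\]
As a function of $t=\rho^2$, one has $\varphi_R'=w_R$ and $t\varphi_R''/\varphi_R'=-\frac12-t/(R^2+t)$. Since $|\partial t|^2\leq t$ and $m\geq2$, this gives
\begin{equation}
-w_R\,\omega\leq i\partial\db\varphi_R\leq w_R\,\omega,\qquad\Lambda i\partial\db\varphi_R\geq\tfrac12w_R,
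\label{phi}
\end{equation}
and also $i\partial\db\varphi_R\geq\omega/(5\rho)$ where $\rho\leq R/2$. Our barriers are the metrics
\[
H_-=He^{A\varphi_R},\qquad H_+=Ge^{-A\varphi_R},
\]
with Gaussian inner products $h_-$ on $M$ and $h_+$ on $M'$.

Curvature decreases in subbundles, so $\Lambda\Theta(H)$ is bounded above near $\Sigma$. In view of (\ref{decay}) we can therefore fix $A>0$, independently of $R$, such that
\begin{equation}
\Theta(H_+)+\Ric\geq0\quad\mbox{and}\quad\Lambda\Theta(H)\leq\tfrac14Aw_R\qquad\mbox{where }\rho\leq R/2 .
\label{inside}
\end{equation}
Where $\rho\geq R/8$ one has $\Theta(H_+)+\Ric=O(1/R)$. So for $R$ large, the metric $H_+e^{-|z|^2}$ on $W$ has positive definite curvature on $\tilde X$, at least $\omega/2$. For $R$ large one also has $H_-\leq H\leq H_+$. Finally $H_\pm=(1+O(1/\rho))H$ at infinity.\\

In the next proposition we consider either $M$ with a metric uniformly equivalent to $H$, or $M'$ with a metric uniformly equivalent to $H_+$. Norms are the Gaussian ones. For real $j$, let $L^2_j$ be the space of measurable sections with $\|\rho^jf\|<\infty$. Let $\calh^j\subset L^2_j$ be the closed subspace of holomorphic sections of the sheaf of the module considered. By Montel's theorem the inclusion $\calh^j\subset\calh^l$ is compact for $j>l$.

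\begin{proposition}
For every real $j$ the following holds.\\
(a) The module is dense in $\calh^j$.\\
(b) The orthogonal projection $P:L^2_0\to\calh^0$ defines a bounded projection $L^2_j\to\calh^j$, and the inner product identifies $\calh^{-j}$ with the dual of $\calh^j$.\\
(c) The operator $(1-P)\bar z_i$ is bounded from $\calh^j$ to $L^2_j$.\\
(d) The operator $P\rho^2:\calh^{j+1}\to\calh^{j-1}$ is Fredholm of index $0$.
\end{proposition}

\proof (a) A holomorphic section of $\calm$ is the sum of an element of $M$ and a section of the sheaf of $M'$. So it suffices to treat $M'$. At infinity, the metric $\rho^{2j}H_+$ on $W$ is equivalent to a power of $\rho$ times a metric which is smooth on $\bar X$. Patch the latter, in a distant shell, to a constant multiple of $H_+$. By the rescaling used for (\ref{decay}), the curvature in the shell is $O(\rho^{-2})$. We obtain a metric which defines the topology of $\calh^j$, which has positive curvature after multiplication by $e^{-|z|^2}$, and whose own curvature is at least $-Ci\partial\db\log\rho^2$ near $Y$.

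Now replace the weight $|z|^2$ by a smooth convex increasing function $\psi_L\leq|z|^2$ of $\log\rho^2$, equal to $|z|^2$ for $\rho\leq L$ and affine for large $\rho$. Then $i\partial\db\psi_L\geq L^2i\partial\db\log\rho^2$ for $\rho\geq L$, so the total curvature stays positive when $L$ is large. Let $\theta$ be a cut-off function equal to $1$ for $\rho\leq L/2$ and to $0$ for $\rho\geq L$, with $d\theta=O(1/L)$. For $f\in\calh^j$, solve $\db u=f\db\theta$ with the weight $\psi_L$ by (\ref{hor}). Then $u\to0$ in $L^2_j$ as $L\to\infty$. The holomorphic section $\theta f-u$ is square integrable against a power of $\rho$. It is therefore meromorphic along $Y$, hence algebraic, and it lies in $M'$. This proves (a).

(b) Let $\varrho=L\varrho_1(|z|/L)$, where $\varrho_1$ is smooth and nondecreasing, $\varrho_1(x)=1$ for $x\leq1$, and $\varrho_1(x)=x$ for $x\geq2$. A factor $\varrho^{2l}$ changes the curvature by $O(L^{-2})$, and only where $|z|\geq L$. Let $f$ be a holomorphic section and $\theta$ a smooth function which is constant for $|z|\leq L$. Solve $\db u=f\db\theta$ on $\tilde X$ for the metric $\varrho^{2l}H_+e^{-|z|^2}$. This gives a holomorphic section $g=\theta f-u$ of the same sheaf as $f$, with
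\begin{equation}
\|\varrho^l(\theta f-g)\|\leq C\|\varrho^lf\db\theta\|
\label{mult}
\end{equation}
whenever the right side is finite. The constant does not depend on $L$, for $L$ large.

Take $f\in\calh^j$ and $\theta=\varrho^{j-l}$, so that $|\db\theta|\leq C\theta/L$. For $L$ large we get $g\in\calh^l$ with
\[
\|\varrho^lg\|\leq2\|\varrho^jf\|,\qquad|\langle\varrho^{j+l}f,g\rangle|\geq\tfrac12\|\varrho^jf\|^2 .
\]
The roles of $j$ and $l$ can be exchanged. Hence $\langle\varrho^{j+l}f,g\rangle$ is a perfect pairing of $\calh^j$ with $\calh^l$. The case $l=-j$ is the asserted duality. For $v\in L^2_j$, define $Pv\in\calh^j$ as the element which has the same pairing with $\calh^{-j}$ as $v$. By (a) these definitions agree for different $j$.

(c) Apply (\ref{mult}) with $l=j$ and with $\theta=\bar z_i$ outside a compact set, and note that $(1-P)\bar z_if=(1-P)(\bar z_if-g)$.

(d) The perfect pairing of $\calh^{j+1}$ with $\calh^{1-j}$ shows that $P\varrho^2:\calh^{j+1}\to\calh^{j-1}$ is invertible. As $\rho^2-\varrho^2$ is bounded, $P\rho^2$ is a compact perturbation of it. $\square$\\

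For these Gaussian inner products, (a) gives $\dom\bar\col=\calh^1$. The adjoint of $Z_i$ is $P\bar z_i$. By (c), an element $f\in\calh^0$ satisfies $P\bar z_if\in\calh^0$ for all $i$ exactly when $f\in\calh^1$. Thus
\begin{equation}
\dom\bar\col=\dom\row^\ast=\calh^1,\qquad\delta(f)=\sum_{i=1}^n\|(1-P)\bar z_if\|^2-m\|f\|^2 .
\label{hankel}
\end{equation}

We now estimate this defect from both sides. The estimates are sharp where a cut-off function $\chi$ equals $1$. Where it vanishes they are cruder but have no error term, and this is what lets them pass through the singularities.

Consider a smooth metric on $\calm|_{X^\circ}$, with curvature $\Theta$. Let $B=1+\Theta+\Ric$, acting on $\calm$-valued $(0,1)$-forms, and let $\tr$ be the trace over the form index. Let $0\leq\chi\leq1$ be smooth. Let $U$ be an open set, with closure in $X^\circ$, which contains all points at distance at most $1$ from the support of $\chi$. Suppose that $\ell\geq1$ and $e>0$ are smooth functions such that, on $U$ and for $j\leq2$,
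\[
|\nabla^jb|\leq C_0\ell^{-1-j},\quad|\nabla^j\chi|\leq C_0\ell^{-j},\quad|\Theta|\leq C_0,\quad\ell^{-3}+\ell^{-1}|\Theta|\leq e,\quad|de|\leq C_0e .
\]
Integrals below are taken against $e^{-|z|^2}\omega^m$.

\begin{proposition}
There is a constant $C$, depending only on $C_0$ and $n$, with the following properties.\\
(i) Suppose that the metric is uniformly equivalent to $H$, and equals $H$ times a smooth function on $\C^n$ near $\Sigma$. Then for $f\in M$
\[
\delta(f)\geq\int\big\langle\big(-\Lambda\Theta+(\chi-\tfrac12\chi^2)\kappa\big)f,f\big\rangle-C\int_Ue|f|^2 .
\]
(ii) Suppose that the metric is uniformly equivalent to $H_+$, and comes from a smooth metric on $W$ whose product with $e^{-|z|^2}$ has positive curvature. Suppose also that $\tilde\omega=\omega$ and $B\geq\frac12$ on $U$. Then for $f\in M'$
\[
\delta(f)\leq\int\big\langle\big(\tr B^{-1}-m-(\chi-\tfrac12\chi^2)\kappa\big)f,f\big\rangle+C\int_Ue|f|^2 .
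\]
\end{proposition}

\proof Let $\nabla=\nabla'+\nabla''$ be the Chern connection, the Gaussian weight included. As $f$ is holomorphic,
\begin{equation}
\nabla_{\bar\beta}\nabla_\alpha f=-(\delta_{\alpha\beta}+\Theta_{\alpha\bar\beta})f .
\label{comm}
\end{equation}
For a compactly supported Lipschitz tensor $q$, integration by parts therefore gives
\begin{equation}
\int\sum q^{\alpha\bar\beta}\langle\nabla_\alpha f,\nabla_\beta f\rangle=\int\sum q^{\alpha\bar\beta}\langle(\delta_{\alpha\beta}+\Theta_{\alpha\bar\beta})f,f\rangle+O\Big(\int|\nabla q||f||\nabla'f|\Big).
\label{ibp}
\end{equation}
Take for $q$ the identity times $e$ times the square of a cut-off function. By Cauchy-Schwarz, the integral of $e|\nabla'f|^2$ over the support of $\chi$ is at most $C\int_Ue|f|^2$. Similarly $\nabla'f$ is square integrable at infinity against every power of $\rho$, so no boundary terms arise there in what follows. We write $\approx$ for equality up to $O(\int_Ue|f|^2)$.

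Put
\[
\eta_i=\db(\bar z_if)=f\,d\bar z_i,\qquad\zeta_i=\tfrac12\chi\nabla''\eta_i,\qquad\sigma_i=\nabla''^\ast\zeta_i .
\]
We omit the index $i$, which is always summed from $1$ to $n$. Since $X$ has the induced metric, $\langle\Gamma\eta,\eta\rangle=\langle(\tr\Gamma)f,f\rangle$ for every endomorphism $\Gamma$. Moreover $(\nabla''\eta)_{\bar\alpha\bar\beta}=f\bar b_{\alpha\beta}$. On the support of $\chi$ we find, using (\ref{comm}) for the last line,
\begin{align*}
(\nabla''^\ast\nabla''\eta)_{\bar\beta}&=-\textstyle\sum_\alpha\bar b_{\alpha\beta}\nabla_\alpha f+O(\ell^{-2}|f|),\\
\sigma_{\bar\beta}&=-\tfrac12\chi\textstyle\sum_\alpha\bar b_{\alpha\beta}\nabla_\alpha f+O(\ell^{-2}|f|),\\
\nabla''\sigma&=\zeta+O\big(\ell^{-1}|\Theta||f|+\ell^{-2}(|f|+|\nabla'f|)\big).
\end{align*}
Let $I_1=\int\chi\kappa|f|^2$ and $I_2=\int\chi^2\kappa|f|^2$. These formulas and (\ref{ibp}) yield
\begin{equation}
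\langle\eta,\sigma\rangle=\tfrac12I_1\approx\langle\nabla''^\ast\nabla''\eta,\sigma\rangle,\qquad\|\zeta\|^2=\tfrac14I_2\approx\|\sigma\|^2\approx\|\nabla''\sigma\|^2 .
\label{terms}
\end{equation}
Since $\ell^{-1}|B-1|\leq Ce$, one can replace $B$ by $1$, up to $\approx$, in $\langle B\eta,\sigma\rangle$ and $\langle B\sigma,\sigma\rangle$. In case (ii) the same holds for $B^{-1}$.

(i) Let $\xi=\eta-\sigma$. One has $\db^\ast\eta_i=-\sum_\alpha\overline{\nabla_\alpha z_i}\,\nabla_\alpha f$, whence $|\db^\ast\eta|^2=|\nabla'f|^2$. Near $\Sigma$ both $f$ and $\nabla'f$ are bounded, and the $\epsilon$-neighbourhood of $\Sigma$ has volume $O(\epsilon^{2m})$. So we may integrate by parts across $\Sigma$. This gives $\|\db^\ast\eta\|^2=\int\langle(m+\Lambda\Theta)f,f\rangle$. It also shows that $\db^\ast\xi_i$ is orthogonal to $M$ and that $\langle\bar z_if,\db^\ast\xi_i\rangle=\langle\eta_i,\xi_i\rangle$. Hence
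\[
\sum_i\|(1-P)\bar z_if\|^2\geq2\re\langle\eta,\xi\rangle-\|\db^\ast\xi\|^2=2m\|f\|^2-I_1-\|\db^\ast\eta-\db^\ast\sigma\|^2 .
\]
From $\db\eta=0$, the Bochner-Kodaira formula (\ref{bk}) and (\ref{terms}) we get
\[
\langle\db^\ast\eta,\db^\ast\sigma\rangle=\langle\nabla''^\ast\nabla''\eta+B\eta,\sigma\rangle\approx I_1,\qquad\|\db^\ast\sigma\|^2\leq\|\nabla''\sigma\|^2+\langle B\sigma,\sigma\rangle\approx\tfrac12I_2 .
\]
Expanding the square gives (i).

(ii) By (\ref{hor}) on $\tilde X$ there are solutions of $\db u_i=\eta_i$ with
\[
\sum_i\|u_i\|^2\leq\langle B^{-1}(\eta-\sigma),\eta-\sigma\rangle+\|\zeta\|^2\approx\int\langle(\tr B^{-1})f,f\rangle-I_1+\tfrac12I_2 .
\]
As $\bar z_if-u_i\in\calh^0$, one has $\|(1-P)\bar z_if\|\leq\|u_i\|$, and (ii) follows. $\square$

\begin{corollary}
If $H_\infty$ satisfies (\ref{he}) and $R$ is large, then $h_-$ is a subsolution on $M$ and $h_+$ is a supersolution on $M'$.
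\end{corollary}

\proof Let $\chi$ be a function of $\rho/R$ which is $0$ for $\rho\leq R/4$ and $1$ for $\rho\geq R/2$. Take $U=\{\rho>R/8\}$, $\ell=\rho$, and for $e$ a constant multiple of $\rho^{-3}+w_R/\rho$. The constant $C_0$ does not depend on $R$. On $U$ one has $e=O(w_R/R)$, and for the metric $H_+$
\[
\tr B^{-1}-m=-\Lambda\Theta(H_+)+\kappa+O(w_R/R).
\]
Where $R/8<\rho\leq R/2$, both $\kappa$ and $\Lambda\Theta(H)$ are $O(w_R/R)$ by (\ref{decay}). Where $\rho\geq R/2$, the same is true of $\Lambda\Theta(H)-\frac12\kappa$ by (\ref{mean}). So on $U$, by (\ref{phi}), the coefficient in (i) for $H_-$ is at least $(A/2-O(1/R))w_R$. The coefficient in (ii) for $H_+$ is at most $-(A/2-O(1/R))w_R$. Both bounds include the error terms. Outside $U$ the coefficients have the required signs by (\ref{inside}). The condition on domains is (\ref{hankel}), and the inequality for $h_+$ extends to $\calh^1$ by density. $\square$

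\section{Existence, uniqueness and the classical limit}

We say that an inner product $h$ on $M$ has {\sl boundary value} $H_\infty$ if $h=h_H(s\,\cdot,\cdot)$, where $s$ is bounded and invertible and $s-1$ is compact. This does not depend on the choice of $H$.

\begin{theorem}
Let $X$ and $M$ be smooth at infinity, with $\dim X=m\geq2$. For every metric $H_\infty$ on $E$ satisfying (\ref{he}), equation (\ref{nek}) has exactly one solution on $M$ with boundary value $H_\infty$. In particular it has a solution whenever $E$ is slope polystable.
\end{theorem}

\proof Let ${\cal P}$ be the set of subsolutions $h$ on $M$ such that $h\geq h_-$ on $M$ and $h\leq h_+$ on $M'$. It contains $h_-$.

This set is stable under $T$. Indeed, for $h\in{\cal P}$ one has $h\leq T(h)$. Hence $T(h)\in\calk(h)\subset\calk(T(h))$, so $T(h)$ is a subsolution. Its restriction to $M'$ lies in $\calk(h_+)$, and is therefore at most $h_+$ by Proposition 2(i).

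The set ${\cal P}$ is also pointwise bounded. For $a\in\C^n$, take $k=h$, $g_0=f$ and $g_i=\bar a_if$ in (\ref{lmi}). This gives
\[
m\,h(f)\leq\sum_{i=1}^nh((z_i-a_i)f).
\]
Iterating at the points of $\Sigma$, we find finitely many $q_j\in\mathfrak a^N$ such that $h(f)\leq\sum_jh_+(q_jf)$ for all $h\in{\cal P}$ and $f\in M$.

Condition (\ref{lmi}) with $k=h$ is preserved by pointwise limits. Thus every chain in ${\cal P}$ has an upper bound in ${\cal P}$, and Zorn's lemma provides a maximal element $h$. It satisfies $T(h)=h$.

The submodule $M'$ is closed in $M$ for $h_H$ and has finite codimension. So there is a bounded projection ${\rm pr}:M\to M'$ with finite-dimensional kernel. On $M'$ the forms $h_+$ and $h_H$ are equivalent by the open mapping theorem. It follows that $h$ is equivalent to $h_H$. Next,
\[
h_--h_H\ \leq\ h-h_H\ \leq\ (h-h\circ{\rm pr})+(h_+-h_H)\circ{\rm pr}+(h_H\circ{\rm pr}-h_H).
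\]
The first and third terms on the right have finite rank. The forms $h_\pm-h_H$ are compact, since $H_\pm/H\to1$ at infinity. Hence $h-h_H$ is compact.

The completion of $M$ for $\Phi_h$ is $\calh^1$. The pointwise inequality $|\row g|^2\leq\rho^2\sum|g_i|^2$ gives $\Pi_h(u)\geq c\|\rho^{-1}u\|^2$, so $p$ is injective. By Proposition 1, $h$ is a solution.

Finally, a nonzero finite-dimensional space of sections stable under the $z_i$ would contain a joint eigenvector. Such a section is supported at a point, which is impossible as $\calm$ is torsion-free. So Proposition 2(ii) applies, in both directions, to any two solutions with the same boundary value. $\square$\\

To obtain a representation of the cubic algebra $\cala$ we need an invariant domain. Let $\calh^\infty=\cap_j\calh^j$ be the space of rapidly decreasing holomorphic sections for $(M,H)$.

\begin{theorem}
For the solution of Theorem 1, the operators $Z_i$ and $Z_i^\dagger$ preserve $\calh^\infty$ and satisfy (\ref{nek}) there. They define a $\ast$-representation of the Yang-Mills algebra on $\calh^\infty$.
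\end{theorem}

\proof Write $Z_i^\ast=P\bar z_i$, so that $Z_i^\dagger=s^{-1}Z_i^\ast s$. It suffices to show that $s$ and $s^{-1}$ are bounded on every $\calh^j$. By (\ref{hankel}), the domain of $\row^\ast$ for $h$ is $s^{-1}\calh^1$. It is also $\calh^1$, since $h$ is a solution. So $s^{\pm1}$ is bounded on $\calh^1$, and by duality on $\calh^{-1}$. Put
\[
F_s=\sum_{i=0}^nZ_i^\ast sZ_i,\qquad F'_s=\sum_{i=0}^nZ_is^{-1}Z_i^\ast .
\]
These are positive definite, hence injective, maps $\calh^1\to\calh^{-1}$, and the equation reads $F_s=sF_s'\,s+ms$. Therefore
\begin{equation}
F'_s(sf)=s^{-1}F_sf-mf,\qquad F_s(s^{-1}f)=sF_s'f+mf\qquad(f\in\calh^1).
\label{boot}
\end{equation}
One has $F_1=P\rho^2$ and $F_1-F_1'=\sum_iPz_i(1-P)\bar z_i$. By Proposition 3(c) and (d), both $F_1$ and $F_1'$ are Fredholm of index $0$ from $\calh^{j+1}$ to $\calh^{j-1}$.

By Proposition 3(b) the $\calh^j$ form an interpolation scale. Suppose that $s^{\pm1}$ is bounded on $\calh^j$ for $|j|\leq J$, where $J\geq1$, and take $j=J-\frac12$. The operators $s^{\pm1}-1$ are compact on $\calh^0$ and bounded on $\calh^J$, hence compact on $\calh^j$ \cite{Cw}. So $F_s,F_s':\calh^{j+1}\to\calh^{j-1}$ are compact perturbations of $F_1,F_1'$. Being injective, they are invertible. For $f\in\calh^{j+1}$ the right sides in (\ref{boot}) lie in $\calh^{j-1}$. By injectivity on $\calh^1$ it follows that $s^{\pm1}f\in\calh^{j+1}$. Duality and interpolation now allow us to replace $J$ by $J+\frac12$, and we conclude by induction. $\square$\\

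Replacing $X$ by $\hbar^{-1/2}X$, one solves in the same way the equation $\sum[Z_i^\dagger,Z_i]=\hbar m$, with the weight $e^{-|z|^2/\hbar}$. In the absence of singularities we can identify the classical limit.

\begin{corollary}
Suppose that $\Sigma$ is empty and that $H_\infty$ satisfies (\ref{he}). Let $H_{cl}$ be a smooth metric on $\calm$ such that $H_{cl}/H\to1$ at infinity, $\Theta(H_{cl})=O(\rho^{-2})$ and
\[
\Lambda\big(\Theta(H_{cl})+\tfrac12\Ric\big)=0 .
\]
Put $g_\hbar(f)=\int_X|f|^2_{H_{cl}}e^{-|z|^2/\hbar}\omega^m$. Let $h_\hbar$ be the solution of $\sum[Z_i^\dagger,Z_i]=\hbar m$ with the same boundary value as $g_\hbar$. Then, for a constant $A$ and all small $\hbar$,
\[
e^{-A\sqrt\hbar}\,g_\hbar\leq h_\hbar\leq e^{A\sqrt\hbar}\,g_\hbar .
\]
\end{corollary}

\proof Use the barriers $H_\pm=H_{cl}\exp(\pm A\sqrt\hbar/\rho)$, with $A\sqrt\hbar\leq1$. Transport them to $\hbar^{-1/2}X$, and apply Proposition 4 with $\chi=1$, $\ell=\rho/\sqrt\hbar$ and $e$ a multiple of $\ell^{-3}$. The constants depend neither on $A$ nor on $\hbar$, and $B=1+O(\ell^{-2})$. On $X$ one has $\Lambda i\partial\db\rho^{-1}\leq-\frac14\rho^{-3}$. On the dilated variety this gives $\pm(\Lambda\Theta(H_\pm)-\frac12\kappa)\geq\frac14A\ell^{-3}$. For $A$ large and $\hbar$ small we thus have a subsolution and a supersolution. The proof of Theorem 1 places the solution between them. $\square$\\

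The limit is thus a Hermitian Yang-Mills metric on $M\otimes K_X^{-1/2}$. For $X=\C^n$ the twist disappears, in agreement with Nekrasov's second conjecture.

\section{Graded modules and stable bundles}

In this section $Y\subset\mathbb P^{n-1}$ is any connected projective manifold of dimension $m-1\geq1$, and $E$ is any holomorphic vector bundle on $Y$. We take for $X$ the cone over $Y$, and
\[
M=\oplus_kM_k,\qquad M_k=H^0(Y,E(k)).
\]
These are smooth at infinity, the extension being the pull-back of $E$ by the projection from the vertex. We choose all metrics $H$ invariant under the circle action, with $\bar H$ pulled back from $Y$. Bounded parts of $X$ then contribute a fraction $O(C^k/k!)$ of the Gaussian norm on $M_k$, and up to a fixed constant
\[
h_H(f)=(1+o(1))\,\Gamma(k+m+\nu)\int_Y|f|^2_{H_\infty}\,\omega_Y^{m-1}\qquad(f\in M_k,\ k\to\infty).
\]
An inner product on $M$ is {\sl graded} if the $M_k$ are orthogonal. In that case $Z_i^\dagger$ maps $M_k$ to $M_{k-1}$, and (\ref{nek}) is a system of equations between finite matrices. It has {\sl Gaussian growth} if it is equivalent to $h_H$. This condition does not depend on the metric $H_\infty$.

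\begin{theorem}
The bundle $E$ is slope polystable if and only if (\ref{nek}) has a graded solution of Gaussian growth on $\oplus_kH^0(Y,E(k))$.
\end{theorem}

\proof If $E$ is polystable, Theorem 1 gives a solution. By uniqueness it is invariant under the circle, hence graded.

Conversely let $h$ be a graded solution of Gaussian growth. Let $H_0$ and $s_\epsilon$ be as in (\ref{uy}). Denote by $g_0$ and $g$ the Gaussian inner products with boundary values $H_0$ and $H_0s_\epsilon$. Fix $C_1$ with $C_1^{-1}g_0\leq h\leq C_1g_0$. We shall prove that $s_\epsilon\leq2C_1^2$ for every $\epsilon$, which implies polystability by the appendix.

Fix $\epsilon$, and let $y_k$ be the maximum of $g/h$ on $M_k$. The sequence $\log y_k$ is bounded. The maximum of $g/g_0$ on $M_k$ tends to $\max_Y\|s_\epsilon\|$, as recalled in the appendix. So it suffices to show that $\liminf y_k\leq2C_1$. Suppose on the contrary that $y_k>2C_1$ for all large $k$.

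Choose $f\in M_k$ with $h(f)=1$ and $g(f)=y_k$. Then $g(f)\geq2g_0(f)$. Apply Proposition 4(i) to $g$, with a fixed $\chi$ equal to $1$ at infinity. By (\ref{mean}) and (\ref{uy}), the coefficient at infinity is $\epsilon|z|^{-2}\log s_\epsilon+O(\rho^{-3})$. Since $s\log s\geq s-1$, radial integration gives, for $k$ large,
\[
\delta_g(f)\geq\frac\epsilon k\big(g(f)-g_0(f)\big)-o(1/k)\,g(f)\geq\frac{\epsilon\,y_k}{4k}.
\]
On the other hand let $a=\sum_{i=1}^nh(z_if)$. The equation and the growth condition give $m\leq a\leq Ck$. Since $f$ is a maximizing vector, $g(f,\cdot)=y_kh(f,\cdot)$. Also $g\leq y_{k\pm1}h$ on $M_{k\pm1}$. The variational formula for the norm of the adjoint then gives
\[
\delta_g(f)\leq y_{k+1}a-\frac{y_k^2}{y_{k-1}}(a-m)-my_k .
\]
With $x_k=y_{k+1}/y_k-1$ we obtain
\begin{equation}
ax_k-(a-m)x_{k-1}\geq\frac{\epsilon}{4k}.
\label{rec}
\end{equation}

Let $\gamma>0$ be small, let $L$ be very large, and put $v_k=\exp(\gamma\log^2(k/L))$. Choose $k$ which maximizes $y_k/v_k$. Since $\log y_k$ is bounded, $\gamma\log^2(k/L)=O(1)$. In particular $k$ tends to infinity with $L$. With $x'_k=v_{k+1}/v_k-1$, maximality gives $x_k\leq x_k'$ and $x_{k-1}\geq x'_{k-1}$. Moreover $x'_{k-1}=O(\sqrt\gamma/k)$ and $x_k'-x'_{k-1}=O(\sqrt\gamma/k^2)$. So the left side of (\ref{rec}) is at most
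\[
a(x'_k-x'_{k-1})+mx'_{k-1}=O(\sqrt\gamma/k).
\]
For $\gamma$ small this is a contradiction. $\square$

\begin{corollary}
If $E$ is slope stable, then $\oplus_kH^0(Y,E(k))$ is in a canonical way a simple unitary module over the Yang-Mills algebra in dimension $2n$. The modules attached to $(Y,E)$ and $(Y',E')$ are isomorphic if and only if $Y=Y'$ and $E'\simeq E(d)$ for an integer $d$.
\end{corollary}

\proof The solution of (\ref{he}) is unique up to a scalar. So the operators $Z_i^\dagger$ given by Theorem 1 are canonical. Twisting $E$ shifts the grading and leaves the metric $H$ unchanged at infinity, so it does not affect them.

Let $V\neq0$ be a submodule over $\cala$. The top degree components of its elements span a graded subspace stable under the $Z_i$ and $Z_i^\dagger$. The orthogonal projection onto this subspace is $S$-linear of degree $0$. It is therefore an endomorphism of $E$, hence the identity. Induction on the degree gives $V=M$.

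Given an isomorphism between two such modules, each of its homogeneous components intertwines the $Z_i$ and the $Z_i^\dagger$. By simplicity a nonzero component is bijective. The two graded $S$-modules are thus isomorphic up to a shift, which proves the last assertion. $\square$\\

As an example, take the conic $z_1^2+z_2^2+z_3^2=0$ and $E=\calo$. The $M_k$ are the irreducible representations of $SO(3)$, of dimension $2k+1$. So $\sum Z_i^\dagger Z_i$ is a scalar on $M_k$, and taking traces in (\ref{nek}) gives its value $2(k+1)^2/(2k+1)=k+\frac32+O(1/k)$. This agrees with $k+m+\nu$, since $m=2$ and $\nu=-\frac12$. The untwisted equation $\Lambda\Theta=0$ on the cone would have given $\nu=0$.

\section*{Appendix}

We collect here the analytic results used above.\\

Consider a Hermitian holomorphic vector bundle on a K\"ahler manifold. Let $B$ be the sum of its curvature and of the Ricci curvature, acting on $(0,1)$-forms with values in the bundle. On such forms one has the {\sl Bochner-Kodaira formula} (see \cite{MM}, Section 1.4)
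\begin{equation}
\db\db^\ast+\db^\ast\db=\nabla''^\ast\nabla''+B .
\label{bk}
\end{equation}
Suppose that the manifold is complete and that $B>0$. Let $\eta$ be a $\db$-closed square integrable $(0,1)$-form. Let $\zeta$ be a smooth tensor such that $\zeta$ and $\nabla''^\ast\zeta$ are square integrable, and put $\eta'=\eta-\nabla''^\ast\zeta$. Then $\db u=\eta$ has a solution with
\begin{equation}
\|u\|^2\leq\langle B^{-1}\eta',\eta'\rangle+\|\zeta\|^2 ,
\label{hor}
\end{equation}
provided that the right side is finite. For $\zeta=0$ this is the {\sl $L^2$ existence theorem} of \cite{Ho}, \cite{De}. The same proof covers the general case. Call the right side $c^2$. For a compactly supported form $\xi$, Cauchy-Schwarz and (\ref{bk}) give
\[
|\langle\eta,\xi\rangle|^2=|\langle\eta',\xi\rangle+\langle\zeta,\nabla''\xi\rangle|^2\leq c^2\big(\|\db\xi\|^2+\|\db^\ast\xi\|^2\big).
\]
By completeness this extends to $\dom\db\cap\dom\db^\ast$. Projecting $\xi$ onto $\ker\db$ gives $|\langle\eta,\xi\rangle|\leq c\|\db^\ast\xi\|$, and the Riesz theorem provides $u$.

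If one regards $u$ and $\eta$ as forms of types $(m,0)$ and $(m,1)$ with values in the bundle twisted by $K^{-1}$, then $\|u\|^2$ and $\langle B^{-1}\eta,\eta\rangle$ depend only on the metric of the twisted bundle, and not on the K\"ahler form. This is why in Section 3 we may solve the equation with $\tilde\omega$ and compute with $\omega$.\\

The {\sl Donaldson-Uhlenbeck-Yau theorem} \cite{Do}, \cite{UY} states that a holomorphic bundle $E$ on a compact K\"ahler manifold $Y$ has a Hermitian Yang-Mills metric if and only if it is slope polystable. For stable $E$ the metric is unique up to a scalar. We also use the following part of the continuity method of \cite{UY} (see \cite{LT}, Chapter 3), written after the conformal change which absorbs $\Ric_Y$. For every $E$ there are a metric $H_0$ and smooth positive endomorphisms $s_\epsilon$, $0<\epsilon\leq1$, such that
\begin{equation}
\Lambda_Y\big(\Theta(H_0s_\epsilon)+\tfrac12\Ric_Y\big)-\mu+\epsilon\log s_\epsilon=0,\qquad\det s_\epsilon=1 .
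\label{uy}
\end{equation}
If the $s_\epsilon$ are uniformly bounded, then (\ref{he}) has a solution, and so $E$ is polystable.\\

Finally, let $s$ be a smooth endomorphism of a Hermitian holomorphic bundle $E$ on a projective manifold $Y$. The {\sl Toeplitz operator} obtained by compressing $s$ to $H^0(Y,E(k))$ has norm tending to $\max_Y\|s\|$ as $k\to\infty$ (\cite{MM}, Section 7.4).

\end{document}
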